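\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\Vol}{\mathrm{Vol}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{Ricci flow from four-dimensional limit spaces with sectional curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every non-collapsed compact Gromov--Hausdorff limit of closed four-manifolds with sectional curvature bounded below is the initial datum of a smooth Ricci flow. The curvature of the flow is bounded by $C/t$, and the negative part of its curvature operator is $o(1/t)$. This settles the existence problem for such limits in the first dimension in which the flow does not preserve lower sectional curvature bounds.

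As applications, the limit is bi-H\"older homeomorphic to a smooth manifold, and each approximating manifold can be flowed for a uniform time outside a bounded number of small balls.
\end{abstract}

\section{Introduction and main results}

Hamilton's Ricci flow \cite{H82},
\[
\partial_t g(t)=-2\Ric(g(t)),
\]
regularizes Riemannian metrics, and one would like it to regularize their singular limits as well. The basic class of such limits consists of the Alexandrov spaces obtained from non-collapsed sequences with sectional curvature bounded below. Can the flow be started from every one of them?

The answer is yes in dimension two by Richard \cite{Ri}, and in dimension three by Simon \cite{Si}; local results are due to Hochard \cite{Ho} and Simon and Topping \cite{ST}. In higher dimensions, Bamler, Cabezas-Rivas and Wilking \cite{BCRW} obtained flows under a lower bound for the curvature operator or a related quantity. Lai \cite{Lai} localized their theorem down to the weakly $\mathrm{PIC}_1$ condition; see also \cite{MT,DHP}. Lee \cite{Lee} replaced the pointwise bound by one of Kato type. We refer to \cite{Sur} for a survey and to \cite{FLS} for uniqueness.

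Each of these results starts from a curvature condition which the flow preserves. From dimension four on, non-negative sectional curvature is not such a condition, as Bettiol and Krishnan \cite{BK} showed. To our knowledge the question has remained open in all these dimensions. In this paper we answer it in dimension four.

\begin{theorem}\label{main}
Given $D,v_0>0$, there exists $C=C(D,v_0)$ such that the following holds: Let $(X,d)$ be a Gromov--Hausdorff limit of closed connected four-manifolds $(M_i,g_i)$ with
\begin{equation}\label{class}
\sec\ge-1,\qquad \mathrm{diam}\le D,\qquad \Vol\ge v_0 .
\end{equation}
Then there exist $T>0$, a smooth structure on $X$ and a smooth Ricci flow $g(t)$, $t\in(0,T]$, on $X$ such that $d_{g(t)}\to d$ uniformly as $t\searrow0$. Moreover,
\begin{equation}\label{concl}
\begin{cases}
|\Rm|_{g(t)}\le C/t,\qquad \inj_{g(t)}\ge\sqrt{t/C},\\
d-C\sqrt t\le d_{g(t)}\le C(d+\sqrt t),\\
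\Rm_{g(t)}\ge-\eps(t)\,t^{-1}\,\I,\qquad\text{where }\lim_{t\to0}\eps(t)=0 .
\end{cases}
\end{equation}
\end{theorem}

Here $\I$ is the curvature operator of the unit sphere. Nothing is assumed about the singular set of $X$. The time $T$ depends on $X$. We do not claim that the flow is unique, nor that the Ricci flows of the closed manifolds $(M_i,g_i)$ exist for a uniform time. For these manifolds we obtain the following.

\begin{cor}\label{balls}
Given $D,v_0>0$, there exist $N,\tau,C>0$ such that the following holds: Let $(M^4,g)$ be closed and satisfy \eqref{class}, and let $r\in(0,1]$. Then outside at most $N$ closed balls of radius $r$ there is a Ricci flow $g(t)$, $t\in[0,\tau r^2]$, with $g(0)=g$ and $|\Rm|\le C/t$.
\end{cor}

By Perelman's stability theorem \cite{K07}, $X$ is homeomorphic to $M_i$ for large $i$, and by Pro and Wilhelm \cite{PW} these $M_i$ are diffeomorphic to each other. The flow supplies metric control.

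\begin{cor}\label{holder}
The space $(X,d)$ in Theorem \ref{main} is bi-H\"older homeomorphic to a closed smooth Riemannian manifold.
\end{cor}

We now outline the proof. Let $\ell\ge0$ be the least number with $\Rm+\ell\,\I\ge0$. Under \eqref{class} neither $\ell$ nor $\int|\Rm|^2$ is bounded. However, the Gauss--Bonnet integrand dominates $\ell^2$ up to lower order terms, and so $\int\ell^2\le C$. This is shown in Section 3. The bound is scale invariant, it is not small, and it does not imply a Kato bound.

Suppose first that $\int\ell^2$ is small on all balls of a definite size. We then use Lai's method \cite{Lai}. The flow is restarted at a geometric sequence of times from conformally completed metrics. The inequality $\partial_t\ell\le\Delta\ell+\scal\,\ell+C\ell^2$ of \cite{BCRW} is integrated with her generalized heat kernel, which absorbs the term $\scal\,\ell$ and survives the restarts. A curvature decay lemma closes the induction. We carry this out in Section 4. Results under smallness of the full curvature tensor can be found in \cite{CCL,CM}.

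In general $\ell^2$ concentrates at finitely many points, as the curvature of Einstein metrics does \cite{An}. We would like to replace a neighborhood of each such point by an expanding soliton, as Gianniotis and Schulze \cite{GS} do for smooth conical points. The difficulty is that our necks are close to cones only in the Gromov--Hausdorff sense, which gives no control on the curvature of a gluing. Running the flow does not help directly, since at a positive time the neck is no longer conical.

We therefore write $g_i=e^{2z}\hat g$, where $\hat g$ turns the necks into long cylinders. We evolve $\hat g$ by a local Ricci flow and $z$ by the heat equation, and then undo the conformal change. The main observation is Lemma \ref{evol}: the negative curvature of $e^{2z(t)}\hat g(t)$ is controlled by a quantity which obeys the same inequality as $\ell$. So Lai's kernel applies to it. The necks become smoothly conical, and can be capped. This is done in Section 5, and the theorem is proved in Section 6.

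\section{Preliminaries}

All manifolds have dimension four unless stated otherwise. We regard $\Rm$ as a symmetric operator on $\Lambda^2$, so that $\scal=2\,\tr\Rm$. If $h$ is a symmetric tensor with eigenvalues $h_i$, then $h\owedge g$ is the operator with eigenvalue $h_i+h_j$ on $e_i\wedge e_j$. Along a flow, $B_t,d_t,dv_t$ refer to $g(t)$, and we omit the index when $t=0$.

\subsection{Local Ricci flows}

The first three lemmas are Lemmas 2.2, 2.6 and 3.4 of \cite{Lai}, in the form in which we need them. They go back to \cite{Ho,ST,BCRW}.

\begin{lem}[Shrinking Lemma]\label{shrink}
If $B(x,r)$ is relatively compact and $|\Rm|\le A/t$ on it, then $B_t(x,r-\beta\sqrt{At})\subset B(x,r)$, with $\beta$ universal.
\end{lem}

\begin{lem}[Conformal Change Lemma]\label{conf}
There is a universal $\gamma\ge1$ with the following property. Let $U$ be open in $(N,g)$ and $\rho\le1$. Suppose $|\Rm|\le\rho^{-2}$, $B(x,\rho)\Subset N$ and $\inj(x)\ge\rho$ for all $x\in U$. Then some open set $\tilde U\subset U$ carries a metric $\tilde g\ge g$, complete on each component, with $|\Rm|\le\gamma\rho^{-2}$ and $\inj\ge\rho/\sqrt\gamma$. Every $x$ with $B(x,2\rho)\Subset U$ lies in $\tilde U$, and $\tilde g=g$ at $x$.
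\end{lem}

For the inequality $\tilde g\ge g$ see \cite[Remark 5.6]{Lai}.

\begin{lem}[Curvature Decay Lemma]\label{decay}
Let $g(t)$, $t\in(0,1]$, be a complete Ricci flow with $\Rm\ge0$ and $\Vol B_t(x,r)\ge vr^4$ for all $x,r,t$. Then $|\Rm|\le C(v)/t$.
\end{lem}

Indeed, one applies \cite[Lemma 3.4]{Lai} to $\lambda^{-2}g(s+\lambda^2t)$ with $\lambda$ large, and lets $s\to0$.

Let $t_0=0<t_1$, and $t_{j+1}=\nu t_j$ for $j\ge1$, where $\nu>1$. Following Lai, a \emph{Ricci flow in expansion} is a finite sequence of complete flows $(N_j,g_j(t))$, $t\in[t_j,t_{j+1}]$, with $N_{j+1}\subset N_j$ and $g_{j+1}(t_{j+1})\ge g_j(t_{j+1})$. A linear parabolic equation is solved on it piece by piece: one takes the bounded solution on $N_j$ and restricts its final value to $N_{j+1}$.

\begin{lem}[{\cite[Proposition 5.5]{Lai}}]\label{kernel}
Suppose that all pieces satisfy $|\Rm|\le\Lambda/t$ and $\Vol B_t(x,\sqrt t)\ge t^2/\Lambda$. Then the solution of $\partial_tu=\Delta u+\scal\,u$ with initial value $f\in C_c(N_0)$ is $\int G(x,t;y)f(y)\,dv(y)$, where
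\begin{equation}\label{gauss}
0\le G(x,t;y)\le At^{-2}\exp\Big(-\frac{d^2(x,y)}{At}\Big),\qquad A=A(\Lambda,\nu).
\end{equation}
\end{lem}

To localize our estimates we use the maximum principle of Lee and Tam.

\begin{lem}[{\cite[Theorem 1.1]{LT}}]\label{mp}
Consider a possibly incomplete Ricci flow with $\Ric\le\alpha/t$. Let $\psi,L\le\alpha/t$ be continuous up to $t=0$, and suppose $(\partial_t-\Delta)\psi\le L\psi$ in the barrier sense wherever $\psi>0$. If $B(x,r)$ is relatively compact and $\psi(\cdot,0)\le0$ on it, then $\psi(x,t)\le C(\alpha,r,l)\,t^l$ for every $l\ge1$ and $t\le1$.
\end{lem}

In \cite{LT} this is stated for large $l$ and small $t$. The other cases follow from these and from $\psi\le\alpha/t$.

\subsection{Regular metrics}

Our modifications will destroy the lower Ricci bound. The following two properties will survive.

\begin{defn}
A metric is \emph{$K$-regular at $(x,r)$} if
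\begin{description}
\item[(R1)] $K^{-1}r^4\le\Vol B(x,r)\le Kr^4$;
\item[(R2)] for every $y\in B(x,r/K)$ and every continuous $f\ge0$,
\[
\inf_\gamma\int_\gamma f\,ds\le Kr^{1/5}\|f\|_{L^5(B(x,r))},
\]
where $\gamma$ runs over the paths from $x$ to $y$ in $B(x,r)$.
\end{description}
It is \emph{$K$-regular at scale $r_0$} if this holds for all $x$ and all $r\le r_0$.
\end{defn}

This notion is scale invariant. A bi-Lipschitz change of the metric changes $K$ and $r_0$ by controlled factors.

\begin{lem}\label{regular}
If $B(x,2r)$ is relatively compact, $\Ric\ge-\Lambda r^{-2}$ on it, and $\Vol B(x,r)\ge r^4/\Lambda$, then the metric is $K(\Lambda)$-regular at $(x,r)$.
\end{lem}

\begin{proof}
(R1) is volume comparison. For $x'\in B(x,r/4)$, comparison of the volume element in polar coordinates and H\"older's inequality give
\[
\int_{B(x',r/2)}\Big(\int_{[x',w]}f\Big)dv(w)\le Cr^4\int_{B(x',r/2)}\frac{f\,dv}{d(x',\cdot)^3}\le Cr^{4+1/5}\|f\|_{L^5(B(x,r))}.
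\]
Apply this to $x'=x$ and $x'=y$, and join both points to a suitable $w\in B(x,r/4)$.
\end{proof}

\section{The negative part of the curvature operator}

\subsection{An integral bound}

Milnor observed that the Gauss--Bonnet integrand of a four-manifold with $\sec\ge0$ is non-negative \cite{Ch}. We need a quantitative form of this fact.

\begin{prop}\label{GB}
A closed four-manifold with $\sec\ge-1$ and $\mathrm{diam}\le D$ satisfies $\int\ell^2\,dv\le C(D)$.
\end{prop}

\begin{proof}
At a given point, $S=\Rm+\I$ has non-negative sectional curvature. By Thorpe's theorem \cite{Th} there is $\kappa\in\mathbb R$ with $T=S+\kappa\,*\ge0$, where $*$ is the Hodge star. Thus $\ell\le1+|\kappa|$.

The symmetric operator $B=T^{1/2}*T^{1/2}$ has at most three positive and at most three negative eigenvalues, so $(\tr B)^2\le3\,\tr B^2$. The Bianchi identity says $\tr(S*)=0$. Hence $\tr B=6\kappa$ and $\tr B^2=\tr(S*S*)+6\kappa^2$. It follows that
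\[
6\kappa^2\le\tr(S*S*)=\tr(\Rm*\Rm*)+\scal+6 .
\]
The right-hand side does not depend on the orientation. Its integral is $8\pi^2\chi(M)+\int\scal+6\Vol M$. These three terms are bounded above in terms of $D$, by Gromov's Betti number theorem \cite{Gr}, Petrunin's bound on the integral of scalar curvature \cite{Pe}, and volume comparison.
\end{proof}

\subsection{An evolution inequality}

For a covector $\xi$, define $\Pi_\xi\ge0$ on $\Lambda^2$ by $\langle\Pi_\xi\omega,\omega\rangle=|\xi\wedge\omega|^2$. For a smooth function $z$, the formula for a conformal change reads
\[
\Rm(e^{2z}g)=e^{-2z}\big(\Rm(g)-\Pi_{dz}-\nabla^2z\owedge g\big).
\]
Let $a\ge0$ be the least number with $\Rm-\Pi_{dz}+a\,\I\ge0$, let $b$ be the operator norm of $\nabla^2z$, and put
\[
\varphi=\varphi(g,z)=a+2b .
\]
Then $\varphi(g,0)=\ell(g)\le\varphi(g,z)$, and
\begin{equation}\label{phi}
e^{2z}\ell(e^{2z}g)\le\varphi(g,z)\le e^{2z}\ell(e^{2z}g)+4b .
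\end{equation}

\begin{lem}\label{evol}
If $g(t)$ is a Ricci flow and $\partial_tz=\Delta z$, then in the barrier sense
\[
(\partial_t-\Delta)\varphi\le\scal\,\varphi+18\varphi^2 .
\]
\end{lem}

\begin{proof}
In an evolving orthonormal frame, with $\Box=\partial_t-\Delta$,
\[
\Box\Rm=2(\Rm^2+\Rm^\#),\qquad\Box\,dz=0,\qquad\Box\nabla_i\nabla_jz=2R_{ikjl}\nabla_k\nabla_lz .
\]
As $\Pi_\xi$ is quadratic in $\xi$, we get $\Box\Pi_{dz}=-2\sum_k\Pi_{\nabla_kdz}\le0$. Lower barriers for $a$ and $b$ are obtained by extending an extremal eigenvector by parallel transport. Where $a=0$ we use the barrier $0$.

Suppose $a>0$, and let $\omega$ be a unit eigenvector of $\Rm-\Pi_{dz}$ for the eigenvalue $-a$. The operator $T=\Rm+a\,\I$ satisfies $T\ge\Pi_{dz}\ge0$, so $T^\#\ge0$. We use the identities
\[
2(T+T\#\I)=\Ric(T)\owedge g=\tfrac12\scal(T)\,\I+T-*T* .
\]
The first is \cite[Lemma 2.1]{BW}. The second holds in dimension four: both sides are algebraic curvature operators with the same sectional curvatures. We have $\scal(T)=\scal+12a$ and
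\[
\Rm^2+\Rm^\#=T^2+T^\#-a\,\Ric(T)\owedge g+3a^2\,\I .
\]
With $q=\langle T\omega,\omega\rangle$, this gives
\[
\Box a\le-2q^2+a(\scal+12a+2q)-6a^2\le\scal\,a+7a^2 .
\]

Next diagonalize $\nabla^2z$, with $e_1$ belonging to the eigenvalue $\pm b$. All sectional curvatures $K_{ij}$ are at least $-a$. Therefore
\[
\Box b\le2b\sum_{j>1}|K_{1j}|\le b\big(\scal-2(K_{23}+K_{24}+K_{34})+12a\big)\le(\scal+18a)\,b .
\]
Adding the two inequalities proves the lemma.
\end{proof}

\section{A local Ricci flow}

In this section $(M,g)$ is closed and $K$-regular at scale $1$, and $z$ is a smooth function with $|\nabla z|\le K$. Put $\varphi_0=\varphi(g,z)$. For $0\le r\le1$ let
\[
m(x,r)=\sup_{r\le s\le1,\ s>0}\Big(s^{-4}\int_{B(x,s)}\varphi_0^{3/2}\,dv\Big)^{2/3}.
\]
We call $(g,z)$ \emph{$\eta$-small on $\Omega$} if $r^2m(x,r)\le\eta$ for all $x\in\Omega$ and $r\le1$. Equivalently, $\int_{B(x,r)}\varphi_0^{3/2}\le\eta^{3/2}r$ for these $x$ and $r$. All these conditions persist when $g$ is scaled up. We write $\Omega^s=\{x:d(x,M\setminus\Omega)>s\}$, so that $M^s=M$.

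\begin{theorem}\label{local}
Given $K\ge1$, there exist positive constants $\eta_0,\tau,c,C$ and $C_l$, $l\ge1$, such that the following holds: Let $(g,z)$ be $\eta_0$-small on an open set $\Omega$. Then on $\Omega^1\times[0,\tau]$ there are a Ricci flow $g(t)$ and a solution $z(t)$ of the heat equation, starting from $g$ and $z$, with $|\nabla z(t)|\le K$. For all $x\in\Omega^3$, $t\in(0,\tau]$ and $r\in(0,c]$:
\begin{description}
\item[(P1)] $|\Rm|\le C/t$, $\inj\ge\sqrt{t/C}$ and $|z(t)-z|\le C\sqrt t$ at $x$;
\item[(P2)] $B_t(x,r)\subset B(x,r+C\sqrt t)$ and $B(x,r)\subset B_t(x,C(r+\sqrt t))$;
\item[(P3)] $g(t)\le\big(1+Ct(1+m(x,0))\big)g$ at $x$;
\item[(P4)] $g(t)$ is $C$-regular at $(x,r)$;
\item[(P5)] for every $l\ge1$, the function $\varphi=\varphi(g(t),z(t))$ satisfies
\[
\Big(r^{-4}\int_{B_t(x,r)}\varphi^{3/2}dv_t\Big)^{2/3}\le C\,m\big(x,\max\{r,\sqrt t\}\big)+C_lt^l .
\]
\end{description}
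\end{theorem}

Letting $r\to0$ in (P5) gives the pointwise bound
\begin{equation}\label{pointwise}
\varphi(x,t)\le C\,m(x,\sqrt t)+C_lt^l .
\end{equation}

\begin{defn}
An \emph{$A$-flow} on an open set $U\subset M$ is a Ricci flow on $U\times[0,T]$ with $g(0)=g$ and the following properties. First, $|\Rm|\le A/t$, and $\inj_{g(t)}(x)\ge\sqrt{t/A}$ whenever $B_t(x,\sqrt{t/A})\Subset U$. Second, there is a kernel $G$ satisfying \eqref{gauss} such that, for every $f\in C_c(U)$, the function $Pf=\int Gf\,dv$ solves $\partial_tu=\Delta u+\scal\,u$ for $t>0$ and attains the initial value $f$ continuously.
\end{defn}

\subsection{A priori estimates}

\begin{lem}\label{apriori}
Given $A,K\ge1$, there exist $\eta_1,T_1\in(0,1)$ and constants $C,C_l$ such that the following holds: Let $(g,z)$ be $\eta$-small on $B(x_0,1)$, where $0<\eta\le\eta_1$. Let $g(t)$ be an $A$-flow on this ball with $T\le T_1$, and let $z(t)$ solve the heat equation there, with $z(0)=z$ and $|\nabla z(t)|\le K$. Then on $B(x_0,\frac14)$ we have $|z(t)-z|\le C\sqrt t$, the bound \textup{(P3)}, and
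\begin{equation}\label{W}
\varphi\le CW^{2/3}+C_lt^l,\qquad W(x,t)\le C\,m(x,\sqrt t)^{3/2}.
\end{equation}
Here $W=P(f^{3/2})$ for some $f\in C_c(B(x_0,\frac12))$ with $0\le f\le\varphi_0$. Moreover,
\begin{equation}\label{incl}
B(x_0,r/K)\subset B_t(x_0,2K^2r)\qquad\text{for }\sqrt t\le r\le\tfrac18 .
\end{equation}
\end{lem}

It is essential that the factor in \eqref{incl} does not depend on $A$.

\begin{proof}
For $T_1$ small, the Shrinking Lemma, Shi's estimates \cite{Shi} and interior estimates for $dz$ give $|\nabla^2z(t)|\le C/\sqrt t$ on $B(x_0,\frac12)$. So there $|z(t)-z|\le C\sqrt t$ and $\varphi\le C/t$.

Choose $f$ as in the statement, with $f=\varphi_0$ on $B(x_0,\frac38)$. For $x\in B(x_0,\frac12)$, summing \eqref{gauss} over dyadic annuli gives
\[
\int_{B(x_0,1/2)}G(x,t;y)\,dv(y)\le C,\qquad W(x,t)\le C\,m(x,\sqrt t)^{3/2}\le C(\eta/t)^{3/2}.
\]
Consider
\[
u=Pf+\sqrt t\,W .
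\]
Supersolutions of this kind are familiar for the semilinear heat equation; see \cite{RS}. By H\"older's inequality $Pf\le CW^{2/3}$, and hence $u\le CW^{2/3}$. For $\eta_1$ small we obtain
\[
18u^2\le C\sqrt{\eta/t}\;W\le\frac{W}{2\sqrt t}=(\partial_t-\Delta-\scal)u .
\]
By Lemma \ref{evol}, $\psi=\varphi-u$ satisfies $(\partial_t-\Delta)\psi\le(\scal+36\varphi)\psi$ wherever it is positive. It vanishes initially on $B(x_0,\frac38)$. Lemma \ref{mp} now gives \eqref{W}.

Write $m=m(\cdot,0)$. By \eqref{W}, at time $s$ we have
\[
-\Ric\le3\varphi\le C\min\{\eta/s,m\}+Cs\le\frac{C\eta m}{\eta+sm}+Cs .
\]
Let $\Lambda(x)$ be the least number with $g(t)\le\Lambda^2g$ at $x$. Integration in time gives
\[
\Lambda\le e^{Ct^2}(1+tm/\eta)^{C\eta}.
\]
We may assume $5C\eta\le1$. Then (P3) follows from Bernoulli's inequality.

Let $\sqrt t\le r\le\frac18$. In the supremum defining $m$, the radii $s\ge r$ contribute at most $\eta r^{-2}$. For the radii $s\le r$ we use the weak $(1,1)$ maximal inequality for $\varphi_0^{3/2}$ on $B(x_0,2r)$, which holds by (R1). Since $\frac23<1$, it shows that the average of $m$ over $B(x_0,r)$ is at most $C\eta r^{-2}$. By Jensen's inequality, the average of $\Lambda^5$ is then at most $e^{5Ct^2}(1+C)^{5C\eta}$. This is at most $2$ for $\eta_1,T_1$ small. Applying (R2) to $\Lambda$ gives \eqref{incl}.
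\end{proof}

\begin{lem}\label{improve}
Given $K$, there exists $A_0\ge1$ such that for every $A$ there are $\eta_2,T_2>0$ with the following property: If $(g,0)$ is $\eta_2$-small on $B(x_0,1)$, and $g(t)$ is an $A$-flow on this ball with $T\le T_2$, then $B_T(x_0,\sqrt T)\Subset B(x_0,1)$ and
\[
|\Rm|(x_0,T)\le A_0/T,\qquad\inj_{g(T)}(x_0)\ge\sqrt{T/A_0}.
\]
\end{lem}

\begin{proof}
The inclusion follows from the Shrinking Lemma. Fix $A$, and consider any sequence of such flows with $\eta_2,T\to0$. Rescale them so that $T=1$. By Hamilton's compactness theorem \cite{H95}, a subsequence converges to a complete pointed flow $(N,g(t),x_\infty)$, $t\in(0,1]$. By \eqref{W} it has $\Rm\ge0$.

Let $\eps\in(0,1)$. By (R1), the initial ball $B(x_0,r/K)$ contains at least $K^{-6}\eps^{-4}$ points which are $\eps r$-separated. So by \eqref{incl} and the Shrinking Lemma, for every $t$ and all large $r$, the ball $B_t(x_\infty,3K^2r)$ contains at least $K^{-6}\eps^{-4}$ points which are $\eps r/2$-separated.

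In a non-negatively curved Alexandrov space of dimension at most three, such a ball contains at most $C(K)\eps^{-3}$ such points \cite{BGP}. Fix $\eps=\eps(K)$ with $C(K)\eps^{-3}<K^{-6}\eps^{-4}$. A volume-collapsing sequence of non-negatively curved four-manifolds subconverges to such a space. Hence there is $v=v(K)>0$ with $\Vol B_t(x_\infty,r)\ge vr^4$ for all large $r$. By volume comparison the same bound holds for all balls.

Lemma \ref{decay} gives $|\Rm|\le C(K)$ at $t=1$. Far out in the subsequence, the unit ball around $x_0$ at time $1$ therefore has curvature and volume bounds depending only on $K$. By \cite{CGT}, the conclusion holds there with some $A_0=A_0(K)$. If no $\eta_2,T_2$ worked for this $A_0$, a sequence of counterexamples would contradict what we have just shown.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

\textbf{Step 1.} We construct the flow by the induction of \cite[Section 6]{Lai}.

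First we fix the constants. Take $A_0$ from Lemma \ref{improve} and $\gamma$ from Lemma \ref{conf}. By Shi's theorem \cite{Shi} and \cite{CGT}, there are $\nu\in(1,2]$ and $\Lambda$, depending only on $K$, with the following property. A complete metric with $|\Rm|\le\gamma A_0/s$ and $\inj\ge\sqrt{s/(\gamma A_0)}$, given at time $s$, flows until time $\nu s$ with
\begin{equation}\label{pieces}
|\Rm|\le\Lambda/t,\qquad\inj\ge\sqrt{t/\Lambda},\qquad\Vol B_t(x,\sqrt t)\ge t^2/\Lambda .
\end{equation}
Take $A\ge\Lambda$ from Lemma \ref{kernel}, and then $\eta_1,T_1,\eta_2,T_2$ from the last two lemmas. Put $\eta_0=\min\{\eta_1,\eta_2\}$ and $L=T_2^{-1/2}$.

Apply Lemma \ref{conf} to $\Omega$ with a very small $\rho$, and flow for a very short time $t_1$. We obtain a complete piece which satisfies \eqref{pieces}, and whose initial metric equals $g$ on $\Omega^{s_1}$, where $s_1=\frac12$.

Suppose that we have a Ricci flow in expansion up to time $t_j\le\tau$ such that:
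\begin{description}
\item[(A1)] all pieces satisfy \eqref{pieces};
\item[(A2)] on $\Omega^{s_j}$ they form a smooth Ricci flow starting from $g$.
\end{description}
By Lemma \ref{kernel} this is an $A$-flow on $\Omega^{s_j}$. For each $x\in U=\Omega^{s_j+L\sqrt{t_j}}$, rescale $B(x,L\sqrt{t_j})$ to unit radius and apply Lemma \ref{improve}. This is possible because $\ell\le\varphi_0$. We find that $(U,g(t_j))$ satisfies the hypotheses of Lemma \ref{conf} with $\rho=\sqrt{t_j/A_0}$. The completed metric starts a new piece on $[t_j,\nu t_j]$, which satisfies \eqref{pieces}. By the Shrinking Lemma, the completion changes nothing on $\Omega^{s_{j+1}}$, where $s_{j+1}=s_j+C\sqrt{t_j}$. So (A1) and (A2) hold for $j+1$.

The total loss is a geometric sum, bounded by $C\sqrt\tau$. For $\tau\le T_1$ small, we get an $A$-flow on $\Omega^1\times[0,\tau]$.

Define $z(t)$ by solving the heat equation on the flow in expansion. On each piece $\sup|\nabla z|$ does not increase, by the maximum principle. It does not increase at the times $t_j$ either, because the metric expands there. By interior regularity, $z(t)$ is smooth on $\Omega^1\times[0,\tau]$.

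\textbf{Step 2.} We verify the estimates. Properties (P1)--(P3) follow from Lemma \ref{apriori} and the Shrinking Lemma.

For $r$ at most a fixed multiple of $\sqrt t$, (P4) follows from Lemma \ref{regular}. For larger $r$, choose $C'$ by (P2) so that the balls $B_y=B_t(y,C'\sqrt t)$ satisfy $B(y,\sqrt t)\subset B_y\subset B(y,C\sqrt t)$. Their volumes are comparable to $t^2$ for both $g$ and $g(t)$. By Fubini's theorem, for $f\ge0$ supported in $B(x,\frac12)$,
\begin{equation}\label{fubini}
C^{-1}\int f\,dv_t\le\int\Big(t^{-2}\int_{B_y}f\,dv_t\Big)dv(y)\le C\int f\,dv_t .
\end{equation}
Together with (P2), this gives (R1) for $g(t)$.

For (R2), put $\bar f(y)=(t^{-2}\int_{B_y}f^5dv_t)^{1/5}$. Let $x'\in B_t(x,r/K')$, where $K'$ and $r/\sqrt t$ are large. Apply (R2) for $g$ to $\bar f$, on a ball whose radius is a small fixed multiple of $r$. By \eqref{fubini}, we get a path $\gamma$ from $x$ to $x'$ with
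\[
\int_\gamma\bar f\,ds\le Cr^{1/5}\|f\|_{L^5(B_t(x,r))}
\]
up to an arbitrarily small error. If $\gamma$ is shorter than $\sqrt t$, the case of small radii applies directly. Otherwise cut it into arcs of length between $\sqrt t$ and $2\sqrt t$. If $C'$ was chosen large, the case of small radii joins the ends of each arc by a path on which the $g(t)$-integral of $f$ is at most $C\sqrt t\,\min\bar f$, the minimum being taken over the arc. Concatenating these paths proves (R2).

Finally let $\bar r=\max\{r,\sqrt t\}$. We claim that for $y\in B(x,\frac12)$,
\[
r^{-4}\int_{B_t(x,r)}G(x',t;y)\,dv_t(x')\le C\bar r^{-4}\exp\Big(-\frac{d^2(x,y)}{C\bar r^2}\Big).
\]
Note that $B_t(x,r)\subset B(x,C\bar r)$. So for $r\le\sqrt t$ the claim is immediate from \eqref{gauss}. For $r\ge\sqrt t$, split the Gaussian into two equal factors. One has integral at most $Ct^2$ by \eqref{fubini}, and the other is at most a constant times the exponential on the right. Integrating the claim against $\varphi_0^{3/2}$ and using \eqref{W} gives (P5). \qed

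\section{Removing the points of concentration}

Let $M_i\to X$ be as in Theorem \ref{main}. In this section $C$ and $c$ depend only on $D$ and $v_0$. So does a small constant $\eta$, to be fixed below. The constants $C$ and $c$ do not depend on $\eta$. We use $\omega$ for bounded non-decreasing functions with $\omega(s)\to0$ as $s\to0$. They may depend on the sequence, but not on $i$.

We recall some facts about $X$ from \cite{BGP,K07}. There are homeomorphisms $h_i:X\to M_i$ whose additive distortion tends to zero, and the volume measures converge. Each point has a unique tangent cone, whose link is connected and has diameter at most $\pi$. Small annuli around the point are homotopy equivalent to the link. By Kapovitch \cite{K02}, the link is a topological sphere.

By Proposition \ref{GB} we may assume that $\ell(g_i)^2dv$ converges to a finite measure $\mu$ on $X$. Let $Q$ be the finite set of atoms of mass at least $\eta^2/2$. Scale all metrics up by a fixed large factor, so that the points of $Q$ are more than $100$ apart and
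\begin{equation}\label{mu}
\mu\big(\bar B(x,10)\setminus Q\big)<\eta^2\qquad\text{for all }x\in X .
\end{equation}
The conclusions of Theorem \ref{main} are invariant under this scaling. We retain $\sec\ge-1$, and $\Vol B(x,r)\ge cr^4$ for $r\le100$. Let $d_i$ be the distance to $h_i(Q)$. If $Q$ is empty, take $\rho=1$ below and omit the caps.

\subsection{Stretching the necks}

\begin{lem}\label{rho}
If the scaling factor is large enough, then for large $i$ there are numbers $s_i\to0$ and smooth functions $\rho=\rho_i\in(0,2]$ on $M_i$ with the following properties:
\begin{enumerate}
\item $\rho$ is within a factor $C$ of $\min\{1,\max\{d_i,s_i\}\}$, and $|\nabla\rho|+\rho|\Delta\rho|\le C$.
\item The integral of $\ell^2$ over $B(x,5)\cap\{d_i\ge s_i\}$ is at most $\eta^2$ for every $x$.
\item Put $H=\frac12\nabla^2\rho^2-|\nabla\rho|^2g_i$. For $2s_i\le s\le\frac14$,
\[
\int_{\{s\le d_i\le2s\}}\big(\ell^2+\rho^{-4}|H|^2\big)dv\le\omega(s).
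\]
\item For $s_i\le s\le1$, two points of $\{s\le d_i\le2s\}$ near the same point of $h_i(Q)$ can be joined in $\{s/2\le d_i\le4s\}$ by a path of length at most $Cs$.
\end{enumerate}
\end{lem}

\begin{proof}
The volume ratio of $X$ at each point of $Q$ has a positive limit at radius zero. So the almost volume cone estimates of Cheeger and Colding \cite[Section 4]{CC} give $\eps_j\to0$ with the following property. For $s=2^{-j}$ and $i\ge i(j)$ there is a smooth function $f_j$ on $\{s/4<d_i<4s\}$ with
\begin{gather*}
\Delta f_j=8,\qquad|\nabla f_j|\le Cs,\qquad|f_j-d_i^2|\le\eps_js^2,\\
s^{-4}\int\big(s^{-2}|\nabla(f_j-d_i^2)|^2+|\nabla^2f_j-2g_i|^2\big)\le\eps_j .
\end{gather*}
By our choice of scale, $\eps_j\le\frac1{100}$ for all $j\ge1$.

By \cite[Theorem 6.33]{CC} there are cut-off functions $\zeta_j$, equal to $1$ on $\{d_i\le2^{-j}\}$ and supported in $\{d_i<2^{1-j}\}$, with $|\nabla\zeta_j|^2+|\Delta\zeta_j|\le C4^j$. Bochner's formula gives $\int|\nabla^2\zeta_j|^2\le C$. Let $J=J(i)$ tend to infinity slowly, put $s_i=2^{-J}$, and define
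\[
\rho^2=(1-\zeta_1)+\sum_{j=1}^{J-1}(\zeta_j-\zeta_{j+1})f_j+\zeta_Js_i^2 .
\]
Then (1) holds.

On $\{2s_i\le d_i\le\frac12\}$ the functions $\zeta_j-\zeta_{j+1}$ add up to $1$. So in those terms of $\nabla\rho^2$ and $\nabla^2\rho^2$ in which they are differentiated, we may replace $f_j$ by $f_j-d_i^2$. It follows that $|\nabla\rho|-1$ and $\nabla^2\rho^2-2g_i$ have mean square at most $\omega(s)$ on $\{s\le d_i\le2s\}$. This bounds $H$.

The bounds for $\ell$ follow from \eqref{mu} and from $\mu(\bar B(p,2s)\setminus\{p\})\to0$, provided that $J$ grows slowly enough. Likewise (4) follows from closeness to the tangent cones.
\end{proof}

Put $z=\log\rho$ and $\hat g=e^{-2z}g_i$. Then $|\nabla z|_{\hat g}\le C$, so $\rho$ varies by a bounded factor on each unit ball of $\hat g$. By Lemma \ref{regular}, $\hat g$ is $K_1$-regular at scale $1$, with $K_1=K_1(D,v_0)$.

The Hessian of $z$ with respect to $\hat g$ is $\rho^{-2}H$. So \eqref{phi} shows that $\varphi_0=\varphi(\hat g,z)$ satisfies
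\begin{equation}\label{phi0}
\varphi_0\le\rho^2\ell(g_i)+4|H|_{g_i},\qquad\text{while}\qquad dv_{\hat g}=\rho^{-4}dv_{g_i}.
\end{equation}
Bochner's formula, a cut-off function and Lemma \ref{rho}(1) give
\begin{equation}\label{H}
\int_{B_{\hat g}(x,r)}|H|_{g_i}^2\,dv_{\hat g}\le Cr^2\qquad\text{for }r\le1 .
\end{equation}
Let $\hat m$ be the function $m$ of the pair $(\hat g,z)$. By H\"older's inequality and Lemma \ref{rho}(2),(3),
\begin{equation}\label{small}
r^2\hat m(x,r)\le C\min\{\eta+r,\ \omega(\rho(x))\}\qquad\text{if }\rho(x)>Cs_i .
\end{equation}
Thus for small $\eta$ and $\lambda$, depending only on $D$ and $v_0$, Theorem \ref{local} applies to $(\lambda^{-2}\hat g,z)$. Scaling back and enlarging $C$, we obtain $(\hat g(t),z(t))$ on $\{\rho>Cs_i\}\times[0,c]$, satisfying (P1)--(P5).

\subsection{Capping the necks}

Fix a time $\theta\in(0,c]$ and a point $p\in Q$. Choose $\sigma_k\to0$. Then choose $i=i_k\to\infty$ so fast that $s_i$ and the distortion of $h_i$ are $o(\sigma_k)$. Let $x_k\in M_i$ be at distance $\sigma_k$ from $h_i(p)$.

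\begin{lem}\label{neck}
A subsequence of the metrics $\sigma_k^{-2}e^{2z(\theta)}\hat g(\theta)$, based at $x_k$, converges smoothly to a cone $\big((0,\infty)\times\Sigma,\ dq^2+q^2g_\Sigma\big)$. Here $\Sigma$ is closed and simply connected, $\sec(g_\Sigma)\ge1$ and $\Vol(g_\Sigma)\ge c$. Under this convergence $d_i/\sigma_k$ stays within a factor $C$ of $q$.
\end{lem}

\begin{proof}
The flows $\hat g(t)$ are defined on $\hat g$-balls around $x_k$ whose radii tend to infinity. By (P1) and (P2), a subsequence of $(\hat g(t),z(t)-\log\sigma_k)$ converges to a complete Ricci flow $(Y,h(t))$, $t\in(0,\theta]$, with a solution $w(t)$ of the heat equation.

By \eqref{pointwise} and \eqref{small}, the function $\varphi=\varphi(h(t),w(t))$ is at most $C_lt^l$ for every $l$. By Lemma \ref{evol} it satisfies $(\partial_t-\Delta)\varphi\le Ct^{-1}\varphi$. The maximum principle gives $\sup\varphi(\cdot,\theta)\le(\theta/t)^CC_lt^l$. Taking $l>C$ and $t\to0$, we find $\varphi(\cdot,\theta)=0$. That is, at time $\theta$,
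\[
\nabla^2w=0,\qquad\Rm\ge\Pi_{dw}.
\]

Points with $d_i=e^{\pm L}\sigma_k$ stay at bounded distance from $x_k$ for each $L$. So $w$ is unbounded in both directions. Lemma \ref{rho}(4) and (P2) give
\[
d_{h(\theta)}(y,y')\le C\big(1+|w(y)-w(y')|\big).
\]
Hence $\alpha=|\nabla w|$ lies in $[c,C]$, and $h(\theta)=\alpha^{-2}dw^2+h_\Sigma$ on $\mathbb R\times\Sigma$ with $\Sigma$ closed and connected. Moreover $\sec(h_\Sigma)\ge\alpha^2$, and $\Vol(h_\Sigma)\ge c$ by (P4). Thus $e^{2w}h(\theta)$ is a cone as claimed, with $q=e^w/\alpha$ and $g_\Sigma=\alpha^2h_\Sigma$.

For large $k$, the copy of $\{q=1\}$ in $M_i$ lies in the image under $h_i$ of an annulus around $p$ with radii comparable to $\sigma_k$. That image lies in the copy of $\{L^{-1}\le q\le L\}$ for some $L$. Since the annulus is simply connected, so is $\Sigma$.
\end{proof}

As $\Sigma$ is three-dimensional, its curvature operator is at least $1$. Deruelle \cite[Theorem 1.3]{De} showed that the cone over any closed simply connected manifold with this property is the smooth asymptotic cone of a complete expanding soliton $E$ with $\Rm\ge0$. Here $E$ has asymptotic volume ratio at least $c$. So it is $C$-regular at every scale.

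Now fix a large $k$, and write $\sigma=\sigma_k$ and $i=i_k$. We require $\sigma\le\theta$ and $i\ge1/\theta$, and use the same $k$ for all $p\in Q$. Each neck contains a whole annulus, so $\{q=1\}$ separates $M_i$. Discard the side which contains $h_i(p)$, and put the metric $e^{2z(\theta)}\hat g(\theta)$ on the rest. Attach the corresponding compact part of a scaled-down copy of $E$, interpolating between the two metrics on $\{1\le q\le2\}$. After division by $\sigma^2$, both metrics can be taken as close to the cone as we like in $C^2(\{1\le q\le4\})$.

We obtain a closed manifold $(M^\theta,g^\theta)$. We call the parts bounded by $\{q=2\}$ its \emph{caps}. Since the cone has $\Rm\ge0$, we can arrange that
\begin{equation}\label{cap}
\ell(g^\theta)\le\theta\sigma^{-2}\qquad\text{on each cap and on its collar }\{2\le q\le4\}.
\end{equation}
A cap together with its collar is $2$-bi-Lipschitz to a part of the rescaled $E$. It has diameter at most $C\sigma$ and volume at most $C\sigma^4$.

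\begin{prop}\label{capped}
The manifolds $(M^\theta,g^\theta)$ are $K_2$-regular at scale $c$ for small $\theta$, with $K_2=K_2(D,v_0)$ independent of $\eta$. The quantities
\[
e_\theta(r)=\sup_x\Big(r^{-1}\int_{B_{g^\theta}(x,r)}\ell(g^\theta)^{3/2}\,dv\Big)^{2/3}
\]
satisfy, for $r\le c$,
\begin{equation}\label{e1}
e_\theta(r)\le C(\eta+\theta)+\omega(r),
\end{equation}
and also
\begin{equation}\label{e2}
\lim_{r\to0}\ \limsup_{\theta\to0}\ e_\theta(r)=0 .
\end{equation}
\end{prop}

\begin{proof}
Choose $C$ with $e^{z(\theta)}\le C\sigma$ on the collars. Let $\varrho=\max\{e^{z(\theta)},C\sigma\}$, extended as a constant over the caps. This function is $C$-Lipschitz for $g^\theta$, and is comparable to $\rho$ outside the caps. We have the following two facts.
\begin{itemize}
\item[(a)] $g^\theta$ is $C$-regular at $(x,r)$ whenever $r\le c\varrho(x)$.
\item[(b)] For $s\le c$, the part of $\{s\le\varrho\le4s\}$ near one point of $Q$ has volume at most $Cs^4$. Any two of its points are joined by a path of length at most $Cs$ on which $\varrho\ge cs$.
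\end{itemize}
Fact (a) follows from (P4) and the regularity of $E$. Fact (b) follows from Lemma \ref{rho}(4), (P2) and (P4), since outside the cap the set in question is covered by a bounded number of $\hat g$-balls of radius $c$.

Summing (b) over dyadic $s$, we see that the part of $\{\varrho\le s\}$ near one point of $Q$ has volume at most $Cs^4$ and diameter at most $Cs$. If $c\varrho(x)\le r$, then $B(x,r)\subset\{\varrho\le Cr\}$. With (a), this gives the upper bound in (R1).

For the remaining assertions of regularity, fix a small constant $c'$. If $\varrho(x)\ge c'r$, they follow from (a) at a radius comparable to $r$. If $\varrho(x)<c'r$, there is $x'\in B(x,r/2)$ with $\varrho(x')=c'r$, and (a) at $x'$ gives the lower volume bound. For $K_2$ large, every $y\in B(x,r/K_2)$ has $\varrho(y)\le2c'r$. By (b), we can pass from $y$ to $x'$ inside $B(x,r)$ with a bounded number of applications of (a) at each dyadic scale $s\le Cc'r$. Each application costs at most $Cs^{1/5}\|f\|_{L^5(B(x,r))}$. The same holds for $x$ in place of $y$. Summing proves (R2).

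We turn to $\ell$. Outside the caps, \eqref{phi} gives $\ell(g^\theta)\le e^{-2z(\theta)}\varphi(\hat g(\theta),z(\theta))$. Let $r\le c\varrho(x)$ and $\hat r=r/\varrho(x)$. By (P5),
\begin{equation}\label{remote}
\Big(r^{-1}\int_{B(x,r)}\ell(g^\theta)^{3/2}\Big)^{2/3}\le C\hat r^2\hat m(x,\hat r)+C\theta .
\end{equation}
For balls which meet a cap, \eqref{cap} gives the bound $C\theta$ instead.

By (a) and (b), a bounded number of such balls cover the set in (b). By \eqref{small}, the integral of $\ell^{3/2}$ over it is at most $Cs(\omega(s)+\theta)^{3/2}$. Summing over dyadic $s$ if necessary, we conclude that the points with $\varrho(x)\le\sqrt r$ contribute at most $\omega(r)+C\theta$ to $e_\theta(r)$. At the other points $\hat r\le\sqrt r$, and \eqref{remote} and \eqref{small} give \eqref{e1}.

To prove \eqref{e2} it remains to treat these other points. We first observe that
\begin{equation}\label{noatoms}
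\lim_{s\to0}\ \limsup_{i\to\infty}\ \sup_x\ s^{-1}\int_{B_{g_i}(x,s)}\ell(g_i)^{3/2}=0 .
\end{equation}
Indeed, given $\eps>0$, remove the $\delta$-balls around the finitely many atoms of $\mu$ of mass at least $\eps/2$. For small $s$, H\"older's inequality bounds the limit superior by $C\eps^{3/4}+C\mu(X)^{3/4}\delta/s$. Now let $\delta\to0$.

By \eqref{phi0}, \eqref{H} and \eqref{noatoms}, after taking $\theta\to0$ we have
\[
\Big(s^{-1}\int_{B_{\hat g}(x,s)}\varphi_0^{3/2}\Big)^{2/3}\le\omega(s)
\]
for all $x$ with $\varrho(x)\ge\sqrt r$ and all $s\in[\hat r,1]$. Only finitely many dyadic radii need to be considered for a fixed $r$. Hence
\[
\hat r^2\hat m(x,\hat r)\le\sup_{\hat r\le s\le1}(\hat r/s)^2\omega(s)
\]
in the limit, and this tends to zero with $r$.
\end{proof}

We now fix $\eta$ so that, in addition, the term $C\eta$ in \eqref{e1} is at most $\eta_0(K_2)/2$.

\section{Proof of Theorem \ref{main}}

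By Proposition \ref{capped} there is $r_1>0$ such that, for all small $\theta$, Theorem \ref{local} applies to $(r_1^{-2}g^\theta,0)$ with $\Omega=M^\theta$. We obtain Ricci flows $g^\theta(t)$ on the closed manifolds $M^\theta$, defined for $t\le T=\tau r_1^2$. Write $d^\theta_t$ for their distance functions. By (P1), (P2) and the Shrinking Lemma,
\begin{equation}\label{d1}
d^\theta_0-C\sqrt t\le d^\theta_t\le C\big(d^\theta_0+\sqrt t\big).
\end{equation}
Define $\pi:M^\theta\to X$ as $h_i^{-1}$ outside the caps, and as $p$ on the cap belonging to $p\in Q$. Its image becomes dense as $\theta\to0$. Below, $o(1)$ refers to $\theta\to0$ and is uniform in $x,y\in M^\theta$.

\begin{claim}\label{rough}
$d(\pi x,\pi y)-o(1)\le d_0^\theta(x,y)\le C\,d(\pi x,\pi y)+o(1)$.
\end{claim}

\begin{proof}
The caps and the discarded parts of $M_i$ have diameter $o(1)$, and their number is fixed. By deleting the portion of a path between its first entry into such a set and its last exit, we may consider only paths outside them.

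Cut such a path into arcs of $\hat g(\theta)$-length $\theta^{1/4}$ and one shorter arc. By (P2), the ends of a full arc have $\hat g$-distance at most $\theta^{1/4}+C\sqrt\theta$. Near the arc, $z$ and $z(\theta)$ differ from one constant by at most $C\theta^{1/4}$. So the $g_i$-distance of its ends is at most $1+C\theta^{1/4}$ times its $g^\theta$-length. The shorter arc contributes $o(1)$. This proves the first inequality. The second follows in the same way from the other inclusion in (P2).
\end{proof}

\begin{claim}\label{sharp}
For every $\eps>0$ there is $C_\eps$, independent of $\theta$, such that
\[
d^\theta_t(x,y)\le d(\pi x,\pi y)+C(\eps+\sqrt t)+C_\eps t+o(1).
\]
\end{claim}

\begin{proof}
Choose $x'$ and $y'$ at random in the $\eps$-balls around $h_i\pi x$ and $h_i\pi y$ in $(M_i,g_i)$. Let $\gamma$ be the minimizing geodesic between them. By the segment inequality \cite[Theorem 2.11]{CC}, the expectation of $\int_\gamma f$ is at most $C_\eps\int_{M_i}f$ for every $f\ge0$.

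If $\gamma$ meets $\{d_i\le\delta\}$, then either it has an endpoint in $\{d_i\le2\delta\}$, or it spends length $\delta$ there. This has probability at most $C_\eps\delta^3$. Fix $\delta=\delta(\eps)$ to make the probability less than $\frac12$. The maximal inequality, used as in Lemma \ref{apriori}, bounds the integral of $\hat m(\cdot,0)$ over $\{d_i\ge\delta\}$ by $C_\eps$. So we can choose $\gamma\subset\{d_i>\delta\}$ with
\[
\int_\gamma\big(1+\hat m(\cdot,0)\big)\le C_\eps .
\]

For small $\theta$ this path lies in $M^\theta$, outside the caps. Along it, the function $m(\cdot,0)$ of $(r_1^{-2}g^\theta,0)$ is at most $C_\eps(1+\hat m(\cdot,0))$. For $g^\theta$-radii below $c\delta$ this follows from \eqref{phi} and (P5), and for larger radii from \eqref{e1}. Applying (P3) to both flows, we get along $\gamma$
\[
g^\theta(t)\le\Big(1+C_\eps(t+\sqrt\theta)\big(1+\hat m(\cdot,0)\big)\Big)^2g_i .
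\]
Hence $d^\theta_t(x',y')\le d_{g_i}(x',y')+C_\eps t+o(1)$. The distances from $x$ to $x'$ and from $y$ to $y'$ are bounded by \eqref{d1} and Claim \ref{rough}.
\end{proof}

The flows $g^\theta(t)$ satisfy (P1) and have bounded diameter. So for some sequence $\theta\to0$ they converge, by means of diffeomorphisms $\Phi_\theta:N\to M^\theta$, to a Ricci flow $g(t)$, $t\in(0,T]$, on a closed manifold $N$. By \eqref{pointwise}, \eqref{e1} and \eqref{e2},
\[
t\sup_N\ell(\cdot,t)\le C\sup_{\sqrt t\le s\le r_1}\frac t{s^2}\,\limsup_{\theta\to0}e_\theta(s)+Cr_1^{-4}t^2 .
\]
The right-hand side tends to zero with $t$. This gives the last line of \eqref{concl}. Reduce $T$ so that $\Ric\ge-1/(4t)$.

For every $t$, the maps $\iota_\theta=\pi\circ\Phi_\theta$ satisfy $d(\iota_\theta x,\iota_\theta y)\le d_t(x,y)+C\sqrt t+o(1)$. Hence a subsequence converges uniformly to a continuous surjection $\iota:N\to X$. Put $\delta=d(\iota x,\iota y)$. By \eqref{d1} and the two claims,
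\begin{equation}\label{d2}
\delta-C\sqrt t\le d_t(x,y)\le\min\big\{C(\delta+\sqrt t),\ \delta+C(\eps+\sqrt t)+C_\eps t\big\}.
\end{equation}
The lower Ricci bound gives
\begin{equation}\label{d3}
d_T(x,y)\le(T/t)^{1/4}d_t(x,y)\le C(T/t)^{1/4}(\delta+\sqrt t).
\end{equation}
Letting $t\to0$ shows that $\iota$ is injective. So it is a homeomorphism, and we use it to identify $N$ with $X$. By \eqref{d2}, $d_t\to d$ uniformly and the second line of \eqref{concl} holds. The first line is inherited from (P1). \qed

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{balls}]
Rescale so that $r=4$. By Lemma \ref{regular}, $g$ is $K(D,v_0)$-regular at scale $1$. By H\"older's inequality there is $\eps=\eps(K)>0$ such that $(g,0)$ is $\eta_0$-small at every $x$ with $\int_{B(x,1)}\ell^2\le\eps$.

Take a maximal disjoint family of unit balls on which this integral exceeds $\eps$. Since $\int\ell^2$ is scale invariant, Proposition \ref{GB} bounds their number by some $N(D,v_0)$. Let $\Omega$ be the set of points at distance greater than $2$ from all their centers. By maximality, $(g,0)$ is $\eta_0$-small on $\Omega$. Step 1 in the proof of Theorem \ref{local} gives the required flow on $\Omega^1$.
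\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
By compactness it suffices to consider points with $\delta=d(x,y)\le\sqrt T$. Taking $t=\delta^2$ in \eqref{d3} gives $d_T\le CT^{1/4}\delta^{1/2}$. For $t=(\delta/2C)^2$, inequality \eqref{d2} gives $d_t\ge\delta/2$. The bound $|\Rm|\le C/t$ then implies $d_T\ge(t/T)^{C'}\delta/2$ for some $C'=C'(D,v_0)$. So the identity map between $(X,d)$ and $(X,g(T))$ is bi-H\"older.
\end{proof}

\end{document}
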